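\documentclass[12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\DDD}{\mathscr{D}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\numberwithin{equation}{section}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[subsection]{Set-up}
\newtheorem{definition}[subsection]{Definition}
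\newtheorem{example}[subsection]{Example}
\renewcommand{\theenumi}{\rm (\roman{enumi})}
\renewcommand{\labelenumi}{\rm (\roman{enumi})}

\begin{document}
\title{On the birational classification of\\ nonrational threefold conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local birational Torelli theorem for conic bundles. A threefold that is neither rational nor birational to a cubic has at most countably many conic bundle structures with $|3K_S+\Delta|=\varnothing$ or, more generally, with the least possible $h^0(3K_S+\Delta)$. The result is applied to $\QQ$-Fano threefolds of index $5$ and $7$.
\end{abstract}

\maketitle

\section{Introduction}
We work over $\CC$. A \emph{standard conic bundle} is a flat morphism $X\to S$ from a smooth projective threefold to a smooth surface whose fibers are conics and whose relative Picard number is one. The surface $S$ is always assumed to be rational, and $\Delta\subset S$ denotes the discriminant curve. Two conic bundles are \emph{equivalent} if some birational map of the total spaces induces a birational map of the bases. A \emph{conic bundle structure} on a threefold $V$ is an equivalence class of standard conic bundles whose total spaces are birational to $V$.

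Classification up to equivalence is a problem about surfaces: one has to classify the curves $\Delta\subset S$ with their double covers. The difficult question is how much of this information is remembered by the field $\CC(X)$.

\begin{theorem}
\label{thm0}
Let $X\to S$ be a standard conic bundle.
\begin{enumerate}
\item\label{thm0:a} If $|2K_S+\Delta|=\varnothing$, then $X$ is rational or birational to a smooth cubic threefold \textup(see \cite[\S\S\,8--9]{P18}\textup).
\item If $|2K_S+\Delta|\neq\varnothing$, then $X$ is not rational \cite{CKPZ}.
\item\label{thm0:c} If $|4K_S+\Delta|\neq\varnothing$, then $X$ has only one conic bundle structure \cite{Sa}.
\end{enumerate}
\end{theorem}

Thus the rationality problem is solved, but the birational classification is open between the two thresholds. Prokhorov and Shokurov \cite{PS} compare birational conic bundles lying outside an algebraic family of exceptions. They conjecture birational rigidity when $2K_S+\Delta$ is big, and also when $3K_S+\Delta$ is pseudoeffective. The hard cases are those birational to Fano threefolds, because a chain of Sarkisov links can then pass through varieties that have not been classified. In the following examples $2K_S+\Delta\sim0$, and the intermediate Jacobian does not see all the moduli.

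\begin{example}
\label{ex:X14}
The hypersurfaces $X_{10}\subset\PP(1,2,3,4,5)$ and $X_{14}\subset\PP(2,3,4,5,7)$ are the extremal nonrational $\QQ$-Fano threefolds of large index studied in \cite{P25}. Both are birational to conic bundles. The second one depends on $7$ moduli, whereas its intermediate Jacobian has dimension $3$ and so depends on at most $6$ (see \cite{FRZ}).
\end{example}

\begin{example}
\label{ex:AM}
Let $\Delta$ be the union of two smooth fibers of a rational elliptic surface with a section. The corresponding conic bundles include the threefolds of Artin and Mumford \cite{AM}. They depend on $10$ moduli and have trivial intermediate Jacobian.
\end{example}

\begin{example}
\label{ex:dP4}
Fix a general canonical curve $\Delta\subset\PP^4$ of genus $5$ with a nontrivial \'etale double cover. The quartic del Pezzo surfaces containing $\Delta$ give a two-dimensional family of conic bundles with the same intermediate Jacobian.
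\end{example}

The number $h^0(3K_S+\Delta)$ depends only on the equivalence class. We call $X\to S$ \emph{economical} if this number is minimal among all conic bundle structures on $X$. This holds automatically if $|3K_S+\Delta|=\varnothing$, and every conic bundle is birational to an economical one. Our main result is the following.

\begin{theorem}
\label{thm:main}
Consider an algebraic family of standard conic bundles with $|2K_S+\Delta|\neq\varnothing$ whose total spaces are birational to each other. Assume that its members satisfy $|3K_S+\Delta|=\varnothing$ or, more generally, that they are economical. Then the family contains only finitely many equivalence classes.
\end{theorem}

There is no generality assumption, and $\Delta$ may be singular or reducible.

\begin{corollary}
\label{cor:main}
A threefold $V$ has uncountably many economical conic bundle structures if and only if it is rational or birational to a smooth cubic threefold.
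\end{corollary}

In particular, a birational class contains at most countably many inequivalent conic bundles from Examples~\ref{ex:AM} and~\ref{ex:dP4}.

\begin{corollary}
\label{cor:Fano}
Let $V$ be a threefold that is neither rational nor birational to a smooth cubic. Then, up to isomorphism, at most countably many quasi-smooth hypersurfaces $X_{10}\subset\PP(1,2,3,4,5)$ and $X_{14}\subset\PP(2,3,4,5,7)$ are birational to $V$. In particular, the birational type of a very general $X_{14}$ depends on $7$ moduli.
\end{corollary}

We do not prove the uniqueness predicted in \cite{PS}. Nor do we treat the structures that are not economical; the second conjecture quoted above predicts that there are none.

Variation of birational types is usually established by Hodge theory, by rigidity, or by degeneration \cite{KT}, \cite{Sh}. We use the decomposition of quantum cohomology under blowups \cite{I23}, which was brought into birational geometry by Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} and applied to conic bundles in \cite{CKPZ}. Quantum cohomology is deformation invariant, so it cannot distinguish two members of a family. We apply it instead to the four-dimensional total space of a family over a complete curve $B$. It turns out to remember the cubic form of the threefold swept out by the bases. If the family is birationally trivial, this form has to be that of a product, and then positivity theorems show that the family is isotrivial.

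The paper is organized as follows. Sections~\ref{sect:pre} and~\ref{sect:qa} contain the necessary facts on conic bundles and on quantum cohomology. In Section~\ref{sect:qcb} we study the quantum cohomology of a conic bundle and of its product with a curve. In Section~\ref{sect:good} we show that the pairs $(S,\Delta)$ do not degenerate in a birationally trivial family. Section~\ref{sect:loc} provides local models for the family of conics. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sect:proof}, and Corollary~\ref{cor:Fano} in Section~\ref{sect:Fano}.

\section{Preliminaries}
\label{sect:pre}
\subsection{Notation}
For a standard conic bundle $X\to S$ we put
\begin{itemize}
\item $N:=2K_S+\Delta$, \ $p:=h^0(3K_S+\Delta)$, \ $\rho:=\operatorname{rk}\Pic(S)=10-K_S^2$;
\item $g:=h^{1,2}(X)=\frac12\Delta\cdot(K_S+\Delta)$;
\item $\iota:=g-K_S^2=\frac12(N^2-3K_S\cdot N)$.
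\end{itemize}
Primed letters refer to a second conic bundle $X'\to S'$. Pullbacks of cohomology classes are usually denoted by the same letters.

\subsection{Standard pairs}
For the following facts see \cite[\S\,3]{P18} and \cite{CI05}. An equivalence class of conic bundles is the same as an isomorphism class of pairs $(\CC(S),\alpha)$, where $\alpha\in\Br(\CC(S))[2]$. The curve $\Delta$ is the ramification curve of $\alpha$. We say that $(S,\alpha)$ is \emph{standard} if $S$ is smooth, $\Delta$ is nodal, and the double covers given by the residues of $\alpha$ ramify at both branches of every node. These are exactly the pairs that come from standard conic bundles, and every $\alpha$ has a standard model. If $\Delta$ has $c\ge1$ connected components, then $\Br(X)\simeq(\ZZ/2)^{c-1}$. Since the covers are nontrivial,
\begin{equation}
\label{eq:stable}
(K_S+\Delta)\cdot C\ge0\qquad\text{for every component }C\subset\Delta.
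\end{equation}

If $\sigma:\tilde S\to S$ is a composition of blowups, then $(\tilde S,\alpha)$ is again standard and
\begin{equation}
\label{eq:terminal}
2K_{\tilde S}+\tilde\Delta=\sigma^*N+Z,\qquad Z\ge0,\quad\operatorname{Supp}Z=\operatorname{Exc}(\sigma).
\end{equation}
In particular, $h^0(N)$ and $p$ depend only on the equivalence class. If $|N|\ne\varnothing$, then by contracting $(-1)$-curves one reaches a standard pair with $N$ nef. We call such a pair, and the corresponding conic bundles, \emph{minimal}.

\begin{lemma}
\label{lemma:G}
Let $(S,\alpha)$ be minimal. Let $S_1$ be a normal projective surface birational to $S$, let $\Delta_1$ be the ramification curve of $\alpha$ on $S_1$, and let $\Theta\ge\Delta_1$ be a $\QQ$-divisor such that $2K_{S_1}+\Theta$ is $\QQ$-Cartier. Take a common resolution $\sigma:\tilde S\to S$, $\sigma_1:\tilde S\to S_1$. Then
\[
G:=\sigma_1^*(2K_{S_1}+\Theta)-\sigma^*N
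\]
is effective and $\sigma_{1*}G\ge\Theta-\Delta_1$. If $G=0$, then $\Theta=\Delta_1$ and $S\dashrightarrow S_1$ is a morphism.
\end{lemma}

\begin{proof}
We have $\sigma_{1*}G=\Theta-\Delta_1+\sigma_{1*}Z$, and $-G$ is $\sigma_1$-nef. So $G\ge0$ by the negativity lemma. If $G=0$, then $\sigma_{1*}Z=0$, that is, $\sigma_1$ contracts every $\sigma$-exceptional curve.
\end{proof}

\begin{lemma}
\label{lemma:types}
Let $X\to S$ be minimal with $|4K_S+\Delta|=\varnothing$. If $N^2>0$, then $\iota=2N^2+3-3p$. If $N^2=0$, then one of the following holds, where $\Phi$ is a general fiber of a fibration $S\to\PP^1$:
\begin{enumerate}
\item[\rm(a)] $N\equiv0$, and $\iota=p=0$;
\item[\rm(b)] $N\equiv d\Phi$ with $d>0$ and $\Phi$ rational, $\iota=3d$, and $p=0$;
\item[\rm(c)] $N\equiv d\Phi$ with $\Phi$ elliptic, $\iota=0$, $p=1$, and $d=1/(4-c)$, where $c$ is the number of connected components of $\Delta$.
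\end{enumerate}
\end{lemma}

\begin{proof}
If $N^2>0$, then $p=1+\frac12N\cdot(N+K_S)$ by the Kawamata--Viehweg theorem, which gives the formula. Let $N^2=0$ and $N\not\equiv0$. By abundance for surfaces $N\equiv d\Phi$. Moreover, $-2K_S\cdot N=\Delta\cdot N\ge0$. If this number is positive, we get~(b).

Otherwise $K_S^2=g\ge0$. By the Hodge index theorem $K_S^2=0$ and $N\equiv-jK_S$, where $j$ is a positive integer because $S$ contains a $(-1)$-curve. Since $|-K_S|\neq\varnothing$ and $|4K_S+\Delta|=\varnothing$, we have $j=1$. Thus $S$ is a Halphen surface, $\Phi\sim-mK_S$, and $\Delta\sim-3K_S$. By \eqref{eq:stable} each connected component of $\Delta$ is either a reduced fiber or the support of the multiple fiber. Hence $(m,c)=(1,3)$, $(2,2)$ or $(3,1)$.
\end{proof}

\section{Quantum algebras}
\label{sect:qa}
\subsection{Definitions}
\label{subsect:qa}
Let $Y$ be a smooth projective variety and let $\pi:Y\to T$ be a morphism to a projective variety. Let $H(Y)\subset H^{\ev}(Y,\CC)$ be the span of the Hodge classes. We consider the big quantum product $\star$ on $H(Y)$ with parameter $\tau=\sum\tau_k\in H(Y)$, $\tau_k\in H^{2k}$, keeping only the curve classes $d$ with $\pi_*d=0$. Its structure constants are series $\sum Q^d\exp(\tau_1\cdot d)f_d(\tau)$, where the $f_d$ are polynomials. The Euler element is
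\[
E=c_1(Y)+\textstyle\sum(1-k)\tau_k.
\]
Let $A(Y/T)$ be the resulting algebra over the algebraic closure of the field of fractions of the coefficients. If $T$ is a point, we write $A(Y)$.

We shall translate $\tau$ and specialize Novikov monomials. This is always done so that the expressions $Q^d\exp(\tau_1\cdot d)$ remain linearly independent over polynomials, and so no new relations among the structure constants arise (cf.\ \cite[\S\,2.3]{CKPZ}). We identify algebras that become isomorphic over a common extension field.

The algebra $A(Y/T)$ is a product of local algebras, which we call its \emph{factors}. For a factor with idempotent $e$ we denote by $\mm$ its maximal ideal and by $\chi$ its character, and we put
\[
\lambda:=\chi(E),\qquad E_0:=e\star(E-\lambda)\in\mm.
\]
The \emph{odd rank} of the factor is the rank of $e$ on the module $H^{\mathrm{odd}}(Y)$.

For a closed subset $W\subset T$, let $I_W\subset H(Y)$ be the space of classes vanishing on $Y\setminus\pi^{-1}(W)$. All our stable maps lie in fibers of $\pi$. Hence $I_W$ is an ideal, and multiplication by a class from $T$ is the cup product. By base change for virtual classes, restriction to the preimage of a general complete intersection in $T$ is a ring homomorphism, the parameter being restricted as well.

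We also regard elements of $H(Y)$ as vector fields on the parameter space. Then the following identities hold (see \cite{He}):
\begin{equation}
\label{eq:F}
\Lie_{a\star b}(\star)=a\star\Lie_b(\star)+b\star\Lie_a(\star),\qquad
\Lie_E(\star)=\star,\qquad \partial_a\lambda=\chi(a).
\end{equation}
The last one is obtained by taking the trace over the factor in $\partial_a(E\star)=a\star+[a\star,\mu]$, where $\mu$ is the grading operator.

The next statement is Iritani's theorem, with a supplement on supports.

\begin{proposition}
\label{prop:blowup}
Let $\tilde Y\to Y$ be the blowup of a smooth subvariety $Z$ of codimension $r$. Then
\[
A(\tilde Y/T)\simeq A(Y/T)\times A(Z/T)^{r-1}.
\]
This isomorphism respects the Euler elements, the odd ranks, the divisor classes pulled back from $T$, and the ideals $I_W$.
\end{proposition}

\begin{proof}
By \cite[Theorem~5.18]{I23}, after an invertible formal change of parameters there is an isomorphism $\Psi$ between the quantum connection of $\tilde Y$ and the sum of those of $Y$ and of $r-1$ copies of $Z$. It preserves parity, and both $\Psi$ and the change of parameters restrict to Hodge classes \cite{I26}. Set $Q^d=0$ for $\pi_*d\ne0$ and compare the polar parts of the connections at $z=0$. We see that the differential $\psi$ of the change of parameters is an algebra isomorphism preserving $E$. It also preserves each divisor class $D$ from $T$, because the derivation of the Novikov ring defined by $D$ is now zero. At $z=0$ we have $\Psi(a)=\psi(a)\star\Psi(1)$, and $\Psi(1)$ is invertible. So it remains to check that $\Psi$ preserves $I_W$.

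The value of $\Psi$ at $Q=\tilde\tau=0$ is given explicitly in \cite[\S\,5.8.1]{I23} (see also \cite[\S\,3]{I26}). In terms of the usual decomposition of $H^*(\tilde Y)$, it is built from restriction to $Z$, the Gysin map of $Z$, and cup products. All of these commute with restriction over $T\setminus W$. Hence the map induced by $\Psi$ from $I_W$ to the target modulo $I_W$ vanishes at $Q=\tilde\tau=0$.

This map is horizontal. Consider a nonzero term of it of lowest order. It cannot involve $\tilde\tau$, as one sees by differentiating. If it is a multiple of $Q^d$, then it is killed by $z(D\cdot d)$ plus a nilpotent operator, where $D$ is ample on $Y$; this is impossible too. So $\Psi$ maps $I_W$ into $I_W$. The ranks of the two sides agree by the blowup formula.
\end{proof}

A birational map over $T$ between smooth projective varieties is a composition of blowups and blowdowns over $T$ \cite{AKMW}. So the two algebras have the same factors, apart from those coming from the centers.

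\begin{lemma}
\label{lemma:surfaces}
If $\dim Z\le1$, then $\dim A(Z)\le2$. If $\dim Z=2$, then every factor of $A(Z)$ satisfies $\mm^3=0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:blowup} we may assume that $Z$ is a minimal surface. If $K_Z$ is nef, the dimension axiom gives $H^{\ge i}\star H^{\ge j}\subset H^{\ge i+j}$. If $Z=\PP^2$, then $\dim A(Z)=3$. If $Z$ is ruled, then $\dim A(Z)=4$, and $A(Z)$ is not local because its specialization relative to the ruling is not.
\end{proof}

\section{Quantum algebras of conic bundles}
\label{sect:qcb}
From now on $B$ is a smooth projective curve of positive genus. For a variety over $B$, let $F$ be the class of a fiber. All rational curves lie in fibers, so $A(Y)=A(Y/B)$. For varieties over $B$ \emph{we replace $c_1(Y)$ by $-K_{Y/B}$ in the definition of $E$}. This changes $E$ by a constant multiple of $F$ and affects neither \eqref{eq:F} nor Proposition~\ref{prop:blowup}.

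\begin{lemma}[cf.\ {\cite[\S\,3.2]{CKPZ}}]
\label{lemma:vertical}
Let $\Sigma\to\Gamma$ be a conic bundle over a curve, with $\Sigma$ smooth and with $\delta$ singular fibers. Let $h=-K_{\Sigma/\Gamma}$ and let $f$ be a fiber. Give all components of singular fibers the same Novikov variable $q$, and take the parameter $t_0+t\cdot\pt$. Then $1,h,f,\pt$ span a subalgebra of the quantum algebra relative to $\Gamma$. It has two factors, and the images of $t_0+h-t\cdot\pt$ in them are
\[
t_0+2q\qquad\text{and}\qquad t_0-2q-\tfrac12\delta f.
\]
\end{lemma}

\begin{proof}
We have $h\star f=2\,\pt$. Only constant maps, the $2\delta$ lines and the fiber through a point contribute to $h\star h$. This gives
\[
h\star h=-\delta\,\pt+q\delta f+4q^2(1+tf).
\]
The roots of this equation are $h=2q+qtf$ and $h=-2q-(qt+\frac12\delta)f$, and correspondingly $\pt=\pm qf$.
\end{proof}

\begin{setup}
\label{setup:weights}
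Let $X\to S$ be minimal and let $h=-K_{X/S}$. We treat together the cases where $\pi:Y\to T$ is $X\to S$ or $X\times B\to S\times B$. We have
\[
H(Y)=U\oplus hH^{\ev}(T),\qquad U:=H^{\ev}(T)\oplus P,
\]
where $P=0$ in the first case and $P\subset H^3(X)\otimes H^1(B)$ in the second. We say that $H^{2k}(T)$ has \emph{degree} $k$ and that $P$ has degree $3/2$.

Denote by $t_0$, $u$, $\theta$, $y$ the coordinates on $H^0(T)$, $H^{\ge4}(T)$, $P$, $hH^{\ev}(T)$, respectively. Replace $Q^d$ by $Q^{\pi_*d}$ and omit the coordinates on $H^2(T)$, letting $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$. For fixed $\beta$, the number of insertions from $H^{\ge4}(T)$ in a nonzero invariant is bounded, since they are pulled back from the space of stable maps to $T$. So, by the dimension axiom, the structure constants lie in $\CC[u][[y,\theta,Q]]$.

For $y=\theta=Q=0$ the product does not depend on $u$, and $h\star h\equiv4$ modulo the ideal generated by $H^{2}(T)$. On $H^3(X)$ the operator $h\star$ is the composition of the cylinder map of the family of lines with its transpose. This is multiplication by $-2$ (see \cite[Ch.~II]{Be}). Let $e$ be the idempotent corresponding to the eigenvalue $-2$ of $h$. Then $e\star:U\to e\star H(Y)$ is bijective. Applying Lemma~\ref{lemma:vertical} to general ample curves in $S$, we get
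\begin{equation}
\label{eq:c1}
\begin{aligned}
e\star c_1(X)&=e\star(-2-\tfrac12N+c_-\pt_S),\\
(1-e)\star c_1(X)&=(1-e)\star(2-K_S+c_+\pt_S)
\end{aligned}
\end{equation}
for some constants $c_\pm$. As in \cite[\S\,3.3]{CKPZ}, we move the origin and work over the local ring
\[
\OOO:=\CC[[t_0-2,\ u-c_-\pt_S,\ y,\ \theta,\ Q]].
\]
The idempotent $e$ lifts uniquely. Put
\[
A^-:=e\star(H(Y)\otimes\OOO),\qquad \DDD:=(1-e)\star(H(Y)\otimes\OOO).
\]
Let $\lambda\in\OOO$ be the mean eigenvalue of $E$ on $A^-$. Let $\xi\in U\otimes\OOO$ be the vector field with $e\star\xi=e\star E$. At the closed point $\xi=-\frac12N$, so $\xi$ preserves the maximal ideal of $\OOO$. By \eqref{eq:F} we have $\xi(\lambda)=\lambda$. The product and $\lambda-t_0$ do not depend on $t_0$, so nothing is lost by passing to $\bar\OOO:=\OOO/(\lambda)$.

On each finite-dimensional truncation of $\bar\OOO$ we can take generalized eigenspaces of $\xi$. We say that an element has \emph{weight} $w$ if all its truncations have generalized eigenvalue $w$. The same language applies to free modules with an operator lying over $\xi$. Any eigenbasis at the closed point lifts to a basis consisting of elements of the same weights.
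\end{setup}

\begin{lemma}
\label{lemma:weights}
All weights of $\bar\OOO$ are nonpositive, and those of the ideal $(\theta)$ are negative. The operator $\Lambda=1+[\xi,\,\cdot\,]$ induces a derivation of the algebra $A^-=(H(Y)\otimes\OOO)/\DDD$. At the closed point it is multiplication by the degree on $U$.
\end{lemma}

\begin{proof}
By \eqref{eq:F} the Lie derivative of $\star$ along an idempotent is zero. Hence its Lie derivative along an element of $\DDD$ takes values in $\DDD$. Since $E-\xi\in\DDD$, we get $\Lie_\xi(\star)\equiv\star$ modulo $\DDD$. It follows that $[\xi,\DDD]\subset\DDD$ and that $\Lambda$ is a derivation of the quotient.

For $y=\theta=Q=0$ we have
\[
\xi=(t_0-2)-\tfrac12N+c_-\pt_S+\textstyle\sum_{k\ge2}(1-k)u_k,\qquad u_k\in H^{2k}(T).
\]
Everything is invariant under the involution that acts by $-1$ on $P$. Hence $\xi$ preserves $(\theta)$, and for $a\in P$ the derivatives $\partial_ae$ and $\partial_a\xi$ at the closed point lie in $P$.

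Let us differentiate $e\star(E-\xi)=0$ along $a$. The term $\partial_ae\star(E-\xi)$ vanishes, because $\DDD$ annihilates $P$ at the closed point. The bilinear map $\partial_a(\star)$ on $H^{\ev}(X)$ vanishes if one argument is $1$. It also vanishes if one argument is divisible by a class $D\in H^2(S)$, since $D$ can be moved to the insertion $a$ and $D\cup a=0$. By the divisor axiom $\partial_a(\star)(h,h)=-2a$. Modulo the ideal generated by $H^2(S)$ we have $e\equiv\frac14(2-h)$ and $E-\xi\equiv h+2$. Therefore
\[
\partial_a\xi=\partial_aE+\partial_a(\star)(e,E-\xi)=-a+\tfrac12a=-\tfrac12a.
\]

These formulas give the value of $\Lambda$ at the closed point. They also show that $\xi$ is triangular on the cotangent space of $\bar\OOO$, with diagonal entries $-\frac12N\cdot\beta$, $0$, $-\frac12$, $1-k$ on $Q^\beta$, $y$, $\theta$, $u_k$. Since $N$ is nef, the assertion on weights follows.
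\end{proof}

Choose a basis $x_i$ of $A^-\otimes\bar\OOO$ whose weights are the degrees $k_i$. The coefficient of $x_l$ in $x_i\star x_j$ has weight $k_i+k_j-k_l$. Thus
\begin{equation}
\label{eq:filtration}
x_i\star x_j\in\langle\, x_l\mid k_l\ge k_i+k_j\,\rangle.
\end{equation}
So $A^-$ gives a single factor of $A(Y)$, and its ideal $\mm$ is spanned by the $x_i$ with $k_i>0$. The element $E_0=e\star\xi$ has weight $1$, and so does $e\star F$ in the case $Y=X\times B$.

\begin{proposition}
\label{prop:threefold}
For $Y=X$ the factor $A^-$ has dimension $\rho+2$ and odd rank $2g$, and $\mm^3=0$. Moreover, $E_0^2=0$ if and only if $N^2=0$.
\end{proposition}

The existence of a factor of dimension $\rho+2$ with $\mm^3=0$ is \cite[Theorem~3.1]{CKPZ}.

\begin{proof}
The idempotent $e$ acts as the identity on $H^3(X)$ at the closed point, hence everywhere. If $E_0^2=0$, then $N^2=0$ by specialization. So only the converse needs a proof.

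Consider the quantum connection
\[
\nabla_z=z\partial_z-z^{-1}E\star+\mu,\qquad\nabla_a=\partial_a+z^{-1}a\star
\]
over $\OOO[[z]]$. At the closed point $E$ has the eigenvalue $0$ on $A^-$ and $4$ on $\DDD$, so the connection splits. Let $M$ be the summand lifting $A^-$, taken modulo $\lambda$. The operator $\nabla_z+\nabla_\xi$ has no pole on $M$ and lies over $z\partial_z+\xi$. Use it to define weights, so that $z$ has weight $1$.

At the closed point $M$ is a free $H^*(S)[[z]]$-module on one eigenvector $v$, of weight $w$ say. Lift the elements $a_i\cup v$, where $a_i$ is a homogeneous basis of $H^*(S)$, to a basis $v_i$ of weights $w+k_i$. In the basis $z^{-k_i}v_i$ the matrix of $\nabla_z$ has entries of weight zero. Since $\bar\OOO$ has no positive weights, this matrix is regular at $z=0$. Its value $R$ at $z=0$ specializes to $w+\frac12N$ at the closed point.

The connection is flat, and its residues along $Q=0$ are nilpotent. Hence, over each truncation of $\bar\OOO$, a gauge transformation that is polynomial in $z^{-1}$ identifies $\nabla_z$ with its value at the closed point. It respects the splitting over Laurent series, since the two summands have different exponential factors. As $R$ has only one eigenvalue at the closed point, $R$ is conjugate to $w+\frac12N$ over every truncation.

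So $N^2=0$ implies $(R-w)^2=0$. The entries of $R$ that raise the degree by one are those of $-E_0\star$, and the entry that raises it by two is zero. Thus the entry of $(R-w)^2$ from degree $0$ to degree $2$ is the only possibly nonzero entry of $(E_0\star)^2$.
\end{proof}

\begin{corollary}
\label{cor:invariants}
Let $X\to S$ be minimal. Then $X$ is neither rational nor birational to a smooth cubic, and every conic bundle structure on $X$ has a minimal model $X'\to S'$. We have $\rho'=\rho$, $g'=g$ and $\iota'=\iota$.

Assume moreover that $X\to S$ is economical and that $|4K_S+\Delta|$ and $|4K_{S'}+\Delta'|$ are empty.
\begin{enumerate}
\item\label{inv:a} If $N^2>0$, then $N'^2\ge N^2$.
\item\label{inv:b} If $N^2=N'^2=0$ and $N\equiv d\Phi\not\equiv0$, then $N'\equiv d\Phi'$ with the same $d$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:blowup} and Lemma~\ref{lemma:surfaces}, factors of dimension at least $3$ are birational invariants of threefolds. Neither $\PP^3$ nor a cubic has one, since their small quantum algebras have dimension $4$ and at least three factors. Together with Theorem~\ref{thm0}\ref{thm0:a}, this gives the first assertion.

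The factor $A^-$ of $X'$ is either the factor $A^-$ of $X$ or a factor of $\DDD$. The latter has rank $\rho+2$ and odd rank $0$. Hence $\rho'\le\rho$ and $g'\le g$, and equalities hold by symmetry.

Suppose that $N^2>0=N'^2$. By Proposition~\ref{prop:threefold} the factor $A^-$ of $X'$ is then the whole of $\DDD$. So $g=0$, and $K_S^2=0$ by \eqref{eq:c1}. Thus $\iota=0$, and Lemma~\ref{lemma:types} gives $p\ge2>p'$, a contradiction. Therefore in \ref{inv:a} we have $N'^2>0$ and $2(N'^2-N^2)=3(p'-p)\ge0$.

In \ref{inv:b} the relations $\iota'=\iota$ and $p'\ge p$ show that both conic bundles are of type (b) or both are of type (c). The number $d$ is determined by $\iota$ in the first case and by $\Br(X)$ in the second.
\end{proof}

The following property distinguishes products among all families.

\begin{definition}
Let $Y$ be a variety over $B$. A factor of $A(Y)$ is \emph{untwisted} if there is a linear form $\varphi$ on $\mm$ such that
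\begin{equation}
\label{eq:untwisted}
\varphi(E_0)=0\qquad\text{and}\qquad x^3=\varphi(x)\,Fx^2\quad\text{for all }x\in\mm.
\end{equation}
\end{definition}

This is a system of linear equations on $\varphi$, so its solvability does not depend on the field of coefficients.

\begin{proposition}
\label{prop:product}
Let $X\to S$ be minimal, and let $Y$ be a smooth projective fourfold birational over $B$ to $X\times B$. Then every factor of $A(Y)$ with $F\mm^3=0$ is untwisted.
\end{proposition}

\begin{proof}
A factor with $\mm^3=0$ is untwisted with $\varphi=0$. By Proposition~\ref{prop:blowup} and Lemma~\ref{lemma:surfaces} we may therefore assume that $Y=X\times B$.

First we prove the assertion at the generic point of the locus $\theta=0$. Here the parameter is $\tau+F\tau'$ with $\tau,\tau'\in H(X)$. By the product formula, the algebra is obtained from $A(X)$ by the change of coefficients $f\mapsto f+F\partial_{\tau'}f$. So each factor has the form $\langle1,F\rangle\oplus\mathfrak n$, where $\mathfrak n$ is induced from the maximal ideal of a factor of $A(X)$. If $F\mm^3=0$, then $\mathfrak n^3=0$. For $x=cF+x_0$ with $x_0\in\mathfrak n$ we get $x^3=3cFx^2$, so we put $\varphi(x)=3c$. The Euler element is the image of that of $X$ minus $F\tau'$. By \eqref{eq:F} its component in $\langle1,F\rangle$ is
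\[
\lambda+F\bigl(\partial_{\tau'}\lambda-\chi(\tau')\bigr)=\lambda.
\]
Hence $\varphi(E_0)=0$.

It remains to see that $\theta$ does not matter. By the decomposition theorem for $F$-manifolds \cite[Theorem~2.11]{He}, which is a formal consequence of \eqref{eq:F}, the algebra $\DDD$ with its elements $E$ and $F$ is constant along the integrable distribution $A^-$. This distribution is transversal to the locus $y=\theta=0$. So the factors of $\DDD$ are the same as for $\theta=0$.

Now consider $A^-$. By \eqref{eq:filtration}, a product of three elements of $\mm$ depends only on their components of degree $1$, and it is a multiple of the unique basis vector of degree $3$. The coefficients of this cubic form have weight zero. So do the coordinates of $F$ and $E_0$ in degree~$1$. By Lemma~\ref{lemma:weights} the subring of weight zero injects into $\bar\OOO/(\theta)$. Thus \eqref{eq:untwisted} is solvable because it is solvable for $\theta=0$.
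\end{proof}

\section{Good reduction}
\label{sect:good}
\begin{setup}
\label{setup:family}
Let $K=\CC(B)$, and let $X_K\to S_K$ be the generic fiber of a family of standard conic bundles, with Brauer class $\alpha$. Let $X\to S$ be a very general member. We assume that
\begin{itemize}
\item $X\to S$ is minimal and economical;
\item all conic bundle structures on $X$ satisfy $|4K_{S'}+\Delta'|=\varnothing$;
\item $X_K$ is birational over $K$ to the constant variety $X\otimes_\CC K$;
\item $\Pic(S_K)=\Pic(S_{\bar K})$.
\end{itemize}
\end{setup}

\begin{proposition}
\label{prop:good}
The surface $S_K$ extends to a smooth projective morphism $T\to B$ with the following properties. The class $\alpha$ is unramified along all the fibers $T_b$. Its specializations $(T_b,\alpha_b)$ are minimal standard pairs. Their discriminant curves are the restrictions $\Delta_b$ of the ramification divisor $\Delta_T$ of $\alpha$.
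\end{proposition}

\begin{proof}
\emph{Step 1. A distinguished divisor over $b\in B$} (cf.\ \cite{dFF}). The divisor $X\times\{b\}$ defines a valuation $v$ of the function field of $X_K$, with residue field $\CC(X)$. Its restriction $w$ to the function field of $S_K$ is divisorial, by comparison of transcendence degrees. It takes the value $1$ on a local parameter at $b$.

Take a regular model of the generic conic over the valuation ring of $w$ whose special fiber is a smooth conic or a pair of lines. The threefold $X$ is rationally connected and not rational, so it is not ruled. By Abhyankar's lemma \cite{Ab}, $v$ is given by a component of the special fiber, and this component is not a line. So $\alpha$ is unramified at $w$, and the conic of the specialized class $\alpha_b$ has function field $\CC(X)$. We have obtained a conic bundle structure on $X$. Let $(S',\alpha_b)$ be its minimal model.

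\emph{Step 2. The minimal model.} For all but finitely many $b$, the divisor $w$ is a fiber of the given family. Choose a smooth projective threefold over $B$ whose generic fiber is a blowup of $S_K$ and on which all the divisors $w$ appear. We may assume that the ramification divisor together with any fiber has simple normal crossing support. Let $D$ be half the horizontal part of the ramification divisor plus finitely many reduced fibers, including all the degenerate or ramified ones. Run the $(K+D)$-minimal model program over $B$. We obtain a $\QQ$-factorial dlt pair $(T,D)$ such that $L:=2(K_T+D)$ is semiample over $B$ \cite{KMM}. By \eqref{eq:terminal} its generic fiber is $S_K$.

Fix $b$. Adding a whole fiber to $D$ does not change the program, so we may assume that $D$ contains the fiber over $b$. Consider a stage at which $w$ is still a divisor $S_1$. It is normal, and by adjunction
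\[
2(K+D)|_{S_1}=2K_{S_1}+\Theta,\qquad\Theta\ge0.
\]
Let $C\subset S_1$ be a curve whose coefficient in $\Theta$ is less than $1$. At the generic point of $C$ the threefold is smooth, and no other component of $D$ contains $C$. By purity $\alpha$ extends over this point, so $\alpha_b$ is unramified along $C$. Thus $\Theta$ contains the ramification curve $\Delta_1$ of $\alpha_b$. Since $|N'|\ne\varnothing$, the divisor $2K_{S_1}+\Theta$ is $\QQ$-linearly equivalent to an effective one. So $S_1$ is not covered by $(K+D)$-negative curves, and it is never contracted.

Hence $w$ is a component $S_1\subset T_b$ of multiplicity one. By Lemma~\ref{lemma:G}, on a common resolution we have
\[
L|_{S_1}=N'+G,\qquad G\ge0.
\]
The curves along which $S_1$ meets the other components of $T_b$ have coefficient $2$ in $\Theta$, so they appear in $G$.

\emph{Step 3. We claim that $G=0$.} Let $A$ be an ample divisor on $T$. Since $L$ is nef over $B$,
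\begin{equation}
\label{eq:degrees}
L^2\cdot S_1\le N^2,\qquad L\cdot A\cdot S_1\le N\cdot A|_S.
\end{equation}
If $N\equiv0$, the claim follows from the second inequality.

If $N^2>0$, then $N'^2\le L^2\cdot S_1\le N^2\le N'^2$ by Corollary~\ref{cor:invariants}\ref{inv:a}. So $G\cdot N'=G\cdot L=G^2=0$, and $G=0$ by the Hodge index theorem.

Let $N\equiv d\Phi\not\equiv0$. Then $(L|_{S_1})^2=L\cdot N'=N'^2=0$. By Corollary~\ref{cor:invariants}\ref{inv:b} and the Hodge index theorem, $N'\equiv d\Phi'$ and $L|_{S_1}\equiv d'\Phi'$ with $d'\ge d$. A general $\Phi'$ is disjoint from $G$ and from the curves contracted to points of $S_1$. So it does not meet the other components of $T_b$. It is therefore a whole fiber of the contraction of $T$ onto a surface defined by $L$. This fiber is reduced, since $T_b$ is reduced along $S_1$. Hence $A\cdot\Phi'=A\cdot\Phi$, and \eqref{eq:degrees} gives $d'\le d$. The claim is proved.

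\emph{Step 4.} Since $G=0$, we have $T_b=S_1$ and $\Theta=\Delta_1$, and $S'\to T_b$ is a birational morphism. Every divisor class on $S$ extends to a $\QQ$-Cartier divisor on $T$, and restriction to $T_b$ preserves intersection numbers. So the Picard number of $T_b$ is at least $\rho=\rho'$. Therefore $T_b=S'$. Now $T\to B$ is smooth, and $\Theta=\Delta_T|_{T_b}$.
\end{proof}

\section{Local models}
\label{sect:loc}
We keep the notation of Proposition~\ref{prop:good}. We do not know whether $\alpha$ is represented by a flat conic bundle with smooth total space over the whole of $T$. Local models will be enough.

\begin{lemma}
\label{lemma:local}
Every point $o\in T$ has a Zariski neighborhood over which $\alpha$ is represented by a flat conic bundle with smooth total space and discriminant $\Delta_T$.
\end{lemma}

\begin{proof}
Let $R$ be the local ring at $o$, let $f$ be an equation of $\Delta_T$, and let $t$ be a local parameter on $B$. By the Gersten complex and purity of the branch locus, the residue of $\alpha$ is an \'etale double cover over the smooth locus of $\Delta_T$. It restricts to the residues of the classes $\alpha_b$.

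First we find a ternary form $q_0$ over $R$ whose conic bundle has regular total space, discriminant $f$, and the same residues as $\alpha$. If $o\notin\Delta_T$, take a split form. If $o$ is a smooth point of $\Delta_b$, the residue is given by a unit $u$, and we take $\langle u,f,-1\rangle$.

Let $o$ be a node of $\Delta_b$. In the completion $\hat R$ we may write $f=xy-t^n$ or $f=xy$. The residue is nontrivial on each punctured branch of $\Delta_b$. In the first case the local fundamental group of $\Delta_T$ is $\ZZ/n$, so $n$ is even. Thus in both cases $f=xy-s^2$, and the residue cover is obtained by adjoining $\sqrt x$ and $\sqrt y$ with $\sqrt x\sqrt y=s$.

Let $\eta$ be the anti-invariant part of the integral closure of $R/(f)$ in this cover. Its completion is generated by $\sqrt x$ and $\sqrt y$. So $\eta$ has two generators $e_1,e_2$, and $e_ie_j\in R/(f)$. Lift $(e_ie_j)$ to a symmetric matrix $M$ over $R$. Then $\det M$ is divisible by $f$ and has multiplicity two, so it generates $(f)$. The form $q_0=M\perp\langle-1\rangle$ has the required residues. Its total space is regular because, after a change of basis, the linear part of $M$ modulo $t$ is $\operatorname{diag}(x,y)$.

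Let $C_0$ be the even Clifford algebra of $q_0$. By purity, $\alpha-[C_0]$ is the class of an Azumaya $R$-algebra. Let $\AAA$ be its tensor product with $C_0$. Then $\hat\AAA$ is a matrix algebra, of size $m$ say, over $\hat C_0$. Modulo $t$ it is a terminal order on a surface, so $\AAA$ has finite global dimension (see \cite{CI05}).

Define the rank of an $\AAA$-module as its length at the generic point. The algebra $\AAA$ has one simple module unless $o$ is a smooth point of $\Delta_b$. In that case it has two, and they occur with equal multiplicities in the top of any projective module. Indeed, they correspond to the two closed points of the domain $(R/(f))[\sqrt u]$, over which a quotient of $\AAA$ is Azumaya. Hence in all cases, of any two finitely generated projective modules, the one of smaller rank is a direct summand of the other.

A module of rank one has a finite projective resolution, so the ranks of projective modules have no common divisor. By the Euclidean algorithm there is a projective module $\mathscr P$ of rank one. Its completion is $\hat C_0^{\,m}$. So $\End_{\AAA}(\mathscr P)$ is an order in the quaternion algebra $\alpha$ whose completion is isomorphic to $\hat C_0$. Its Severi--Brauer scheme (see \cite{CI12}) is the required conic bundle.
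\end{proof}

\begin{corollary}
\label{cor:support}
Let $\pi:Y\to T$ be any smooth projective model of the conic $\alpha$. Let $e$ be the idempotent of a factor of $A(Y/T)$ whose restriction to a general conic is nonzero. Then $e\star I_{T_b}\subset F\cup H(Y)$ for all $b\in B$, after extension of coefficients.
\end{corollary}

\begin{proof}
For $W\neq T$ the space $I_W$ is spanned by algebraic cycles on $\pi^{-1}(W)$. Indeed, it consists of Gysin images of Hodge classes on varieties of dimension at most three. By induction on dimension, it suffices to prove that for every irreducible $W\subset T_b$ there is a closed subset $W'\subsetneq W$ with
\begin{equation}
\label{eq:support}
e\star I_W\subset e\star\bigl(F\cup H(Y)+I_{W'}\bigr).
\end{equation}
Centers of blowups do not dominate $T$, so our factor does not come from a center. By Proposition~\ref{prop:blowup} we may check \eqref{eq:support} on any model. Take one that contains the conic bundle of Lemma~\ref{lemma:local} near the generic point of $W$.

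If $\dim W>0$, the conic over $\CC(W)$ is irreducible. This is because either $W\not\subset\Delta_T$ or $W$ is a component of the ramification curve $\Delta_b$ of $\alpha_b$. If $W$ is a point and the conic is a pair of lines, then these lines are homologous, since the residue cover of the corresponding component of $\Delta_T$ is irreducible.

So, modulo cycles over a smaller subset, $I_W$ is spanned by $\pi^*[W]$ and $K_Y\cup\pi^*[W]$. Finally, $[W]$ is divisible by $F$, because $H^{\ev}(T,\QQ)\to H^*(T_b,\QQ)$ is surjective.
\end{proof}

\section{Birationally trivial families}
\label{sect:proof}
We keep Set-up~\ref{setup:family} and the family $T\to B$ of Proposition~\ref{prop:good}. Put $N_T:=2K_{T/B}+\Delta_T$.

\begin{proposition}
\label{prop:cubic}
There is a linear form $\varphi$ on $H^2(T,\QQ)$ such that
\[
D^3=\varphi(D)\,F\cdot D^2\quad\text{for all }D,\qquad\varphi(K_{T/B})=\varphi(\Delta_T)=0.
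\]
\end{proposition}

\begin{proof}
The class $\alpha$ is unramified along the fibers. So we can choose a smooth projective model $\pi:Y\to T$ that extends $X_K\to S_K$ and is a smooth conic fibration over the generic point of each $T_b$.

\emph{Step 1. A degeneration.} Let $A$ be ample on $T$, and substitute $\varepsilon^{A\cdot\pi_*d}Q^d$ for $Q^d$. We get an algebra over a power series ring $k[[\varepsilon]]$, with generic fiber $A(Y)$ and special fiber $A(Y/T)$.

All lines in general singular conics are homologous in $Y$. Let $q$ be the corresponding variable, with the divisor coordinates absorbed into it. The quantum algebra of a general conic has a character that sends $-K_Y$ to $-2q$. It selects a factor of $A(Y/T)$. Let $e$ be the lift of its idempotent to $k[[\varepsilon]]$.

The restriction $H(Y)\to H(X)$ is surjective. It is a ring homomorphism, and the restricted parameter is generic for $X$. By uniqueness of lifts of idempotents, $e$ restricts to the idempotent of the factor $A^-$ of Proposition~\ref{prop:threefold}.

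\emph{Step 2. The algebra $e\star A(Y)$ is local.} Otherwise, since $A^-$ is local, it contains a nonzero idempotent $e'$ whose restriction to $X$ vanishes. Let $B^\circ\subset B$ be an affine open set over which $Y$ is smooth. It is covered by two open sets, each a disjoint union of contractible ones. The class $e'$ vanishes over both of them. All evaluation maps commute with the projection to $B$, so the product of two pullbacks of $e'$ to a space of stable maps vanishes over $B^\circ$. Hence
\[
e'=e'\star e'\in\textstyle\sum_bI_{T_b}.
\]

The spaces $F\cup H(Y)\subset I_{T_b}$ are ideals over $k[[\varepsilon]]$. On their quotient $e$ acts as an idempotent, which is zero modulo $\varepsilon$ by Corollary~\ref{cor:support}. So it is zero. Thus $e'=e\star e'$ is divisible by $F$. Then $e'$ is nilpotent, a contradiction.

\emph{Step 3. Passage to the limit.} The class $F\cup x$ depends only on $x|_X$. Hence the factor $e\star A(Y)$ satisfies $F\mm^3=0$. By Proposition~\ref{prop:product} it is untwisted.

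Its maximal ideal is the kernel of the trace, so it specializes to the maximal ideal at $\varepsilon=0$. There, for $x=e\star D$ with $D\in H^2(T)$, we have
\[
x^3=(D^3)\,e\star\pt_T,\qquad Fx^2=(F\cdot D^2)\,e\star\pt_T.
\]
Here $e\star\pt_T\ne0$, since it is the direct image of the restriction of $e$ to a conic. In particular, the quadratic map $Fx^2$ is nonzero modulo $\varepsilon$. By Gauss's lemma the form $\varphi$ in \eqref{eq:untwisted} has no pole, so \eqref{eq:untwisted} holds at $\varepsilon=0$ as well. Writing $\varphi(D)$ for $\varphi(e\star D)$, we get $D^3=\varphi(D)F\cdot D^2$. In particular, $\varphi$ is rational and $\varphi(F)=3$.

Still at $\varepsilon=0$, put $x_0=E_0+\frac12e\star N_T$. Let $\Gamma\subset T$ be a general complete intersection curve. Every class in $H(Y)$ restricts to the subalgebra of Lemma~\ref{lemma:vertical} for $\pi^{-1}(\Gamma)\to\Gamma$. Here $\delta=\Delta_T\cdot\Gamma$, and $-K_{Y/B}$ restricts to $h-(K_{T/B}\cdot\Gamma)f$. That lemma shows that $x_0$ restricts to zero. Hence $x_0$ is annihilated by the product of any two divisors on $T$. Polarizing \eqref{eq:untwisted}, we obtain
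\[
3x_0x^2=\varphi(x_0)Fx^2+2\varphi(x)Fxx_0.
\]
Taking $x=e\star A$ gives $\varphi(x_0)=0$. Therefore $\varphi(N_T)=0$.

\emph{Step 4. The canonical class.} Let $H_0=\ker\varphi$. It maps isomorphically onto $H^2(S,\QQ)$, and the cubic form vanishes on it. Let $s\in H^4(T,\QQ)$ be the class with $s\cdot H_0=0$ and $s\cdot F=1$. Then $\QQ\oplus H_0\oplus\QQ s$ is a subring. It gives a ring isomorphism
\[
H^*(T,\QQ)\simeq H^*(S,\QQ)\otimes H^*(B,\QQ)
\]
compatible with integration along the fibers. The class of the diagonal in $T\times_BT$ is therefore given by the usual K\"unneth formula for $S$. Restricting it to the diagonal, we find that the relative tangent bundle has $c_2=(\rho+2)s$.

The derived direct image of $\OOO_T$ on $B$ is $\OOO_B$. So the Grothendieck--Riemann--Roch theorem gives $K_{T/B}\cdot c_2=0$. Thus $K_{T/B}\in H_0$, and then $\Delta_T\in H_0$ as well.
\end{proof}

\begin{corollary}
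\label{cor:curve}
The pairs $(\CC(T_b),\alpha_b)$, $b\in B$, fall into finitely many isomorphism classes.
\end{corollary}

\begin{proof}
On every fiber the divisor $K+\Delta=\frac12(N+\Delta)$ is nef, by \eqref{eq:stable}. Hence so is $3K+2\Delta=N+(K+\Delta)$.

Suppose that $3K+2\Delta$ is big on the fibers. The relative canonical model of $(T,\frac23\Delta_T)$ is then a family of stable klt pairs. If it were not isotrivial, $K_{T/B}+\frac23\Delta_T$ would be nef and big (see \cite{KP} and \cite[Proposition~2.15]{PX}). But its cube is zero by Proposition~\ref{prop:cubic}.

Suppose that it is not big. By the Hodge index theorem $N$ and $K+\Delta$ are proportional. So $K+c\Delta\equiv0$ on the fibers for some $0<c\le\frac12$. Thus $K_{T/B}+c\Delta_T$ is the pullback of a $\QQ$-divisor on $B$, which has degree zero by Proposition~\ref{prop:cubic}. All the fibers $(T_b,c\Delta_b)$ are klt, so this divisor is the moduli part of the canonical bundle formula. By \cite[Theorem~3.3]{Am}, the moduli part over a curve has positive degree unless the general fibers are isomorphic as pairs.

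In both cases, for general $b$ the pair $(T_b,\Delta_b)$ has a birational contraction onto one fixed pair $(\bar S,\bar\Delta)$. By purity $\alpha_b$ lies in the $2$-torsion of the Brauer group of the smooth locus of $\bar S\setminus\bar\Delta$. This group is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm0}\ref{thm0:c} we may assume that all conic bundle structures on our threefold have $|4K_S+\Delta|=\varnothing$.

First let the base be a curve. Birational maps between the members and a fixed threefold are parametrized by countably many varieties, so one of these varieties dominates the base. Hence, after a finite base change and passage to a minimal model of the generic fiber, we are in Set-up~\ref{setup:family}. Then Corollary~\ref{cor:curve} applies.

Now let the base $M$ be any irreducible variety. The relation of equivalence is a countable union of constructible subsets of $M\times M$. Suppose that none of them is dense. Choose a pair of points outside all their closures, and an irreducible curve $C\subset M$ through both points. Then on $C\times C$ the relation is contained in countably many curves. This is impossible, because $C$ contains an uncountable equivalence class. So the relation contains a dense open subset of $M\times M$, and a dense open subset of $M$ lies in one class. We conclude by Noetherian induction.
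\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The economical conic bundles together with a birational map to $V$ are parametrized by countably many varieties. If $V$ is neither rational nor birational to a cubic, they satisfy $|2K_S+\Delta|\ne\varnothing$ by Theorem~\ref{thm0}\ref{thm0:a}. So Theorem~\ref{thm:main} applies.

For the converse, note that nonrational components of $\Delta$ are, up to birational isomorphism, invariants of the equivalence class. Every smooth plane cubic is the discriminant of a rational conic bundle. The projections of a smooth cubic threefold from its lines give a two-dimensional family of plane quintics in moduli \cite{DS}. In both cases $|3K_S+\Delta|=\varnothing$.
\end{proof}

\section{$\QQ$-Fano threefolds of index $5$ and $7$}
\label{sect:Fano}
\begin{proof}[Proof of Corollary~\ref{cor:Fano}]
A quasi-smooth hypersurface of either type can be written as
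\[
w^2=zv^2+a(x,y,z)\,v+b(x,y,z),
\]
where the weights of $(x,y,z,v,w)$ are $(1,3,2,4,5)$ or $(2,3,4,5,7)$ (cf.\ \cite[\S\,6]{P25}). Put $D=a^2-4zb$. Quasi-smoothness at the coordinate point of $y$ implies that $D$ involves $y$.

The projection to the plane with coordinates $x,y,z$ has a conic as its generic fiber. In both cases this plane $S_1$ is isomorphic to $\PP(1,2,3)$. The ramification curve $\Delta_1$ is contained in $\{D=0\}$ for $X_{10}$, and in $\{D=0\}\cup\{y=0\}$ for $X_{14}$. Each of these divisors has degree $12$ on $\PP(1,2,3)$, that is, it lies in $|-2K_{S_1}|$. Taking direct images, we see that $|3K_S+\Delta|=\varnothing$ on a standard model.

Assume that the hypersurface is birational to $V$. Then $|2K_S+\Delta|\ne\varnothing$. So the divisor of degree $12$ above is reduced and equal to $\Delta_1$. Apply Lemma~\ref{lemma:G} with $\Theta=\Delta_1$. The divisor $G\equiv-\sigma^*N$ is effective and antinef, hence zero. So $(S_1,\Delta_1)$ is a contraction of the minimal pair $(S,\Delta)$. By Corollary~\ref{cor:main} there are countably many possibilities for $(S,\Delta)$, and each has countably many contractions. Hence there are countably many possibilities for $D$, up to a scalar and a graded change of $x,y,z$.

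Fix $D$. Up to a scalar, the coefficient of $v^2$ is a member of the pencil $z+cx^2$ modulo which $D$ is a square. Since $D$ is squarefree and involves $y$, there are only finitely many such members. Once one of them is chosen, $a$ is determined up to sign modulo it, and $b$ is determined by $a$. Different choices of $a$ differ by a change of the coordinate $v$. This proves the first assertion.

A very general $X_{14}$ is not rational \cite{Ok}. It is not birational to a smooth cubic, because the intermediate Jacobian of a cubic is an irreducible five-dimensional non-Jacobian \cite{CG}, while that of $X_{14}$ has dimension $3$. So its birational class meets the seven-dimensional moduli space in at most countably many points.
\end{proof}

\end{document}
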